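\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\seq}{\mathbf}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\al}{\alpha}
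\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\title[The reflection principle in smooth and ultradifferentiable classes]
{The reflection principle for essentially finite CR manifolds in smooth and ultradifferentiable classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the reflection principle of Baouendi, Jacobowitz, and Treves from real analytic to smooth and to ultradifferentiable CR manifolds. A sufficiently differentiable CR diffeomorphism between minimal, essentially finite generic submanifolds is as regular as the manifolds are. This holds in $C^\infty$, in all Gevrey classes, and in the Roumieu and Beurling classes of strongly log-convex weight matrices of moderate growth, quasianalytic or not. No pseudoconvexity is needed. As an application, proper holomorphic mappings between bounded pseudoconvex domains of finite type extend to the closure in the ultradifferentiable class of the boundaries. In contrast with the analytic case, essential finiteness cannot be weakened to holomorphic nondegeneracy.
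\end{abstract}

\keywords{Reflection principle, CR mappings, essential finiteness, ultradifferentiable classes, almost analytic extensions, proper holomorphic mappings}
\subjclass[2020]{26E10, 30D60, 32H40, 32V10, 32V40}

\maketitle

\tableofcontents

\section{Introduction}

A CR mapping between real submanifolds of complex space is often forced to be as regular as the manifolds themselves. Results of this kind are called reflection principles. For real analytic manifolds the basic theorem is due to Baouendi, Jacobowitz, and Treves \cite{BJT}. Its nondegeneracy hypothesis, essential finiteness, is satisfied at every point of finite D'Angelo type.

Outside the analytic category the Schwarz reflection is replaced by an almost analytic one, as in the work of Nirenberg--Webster--Yang \cite{NWY} and Pinchuk--Khasanov \cite{PK} on smooth strictly pseudoconvex hypersurfaces. Dynkin \cite{Dynkin} described Denjoy--Carleman classes by almost analytic extensions. F\"urd\"os, Nenning, Rainer, and Schindl \cite{FNRS} extended this description to weight matrices and built an ultradifferentiable microlocal analysis on it. Together with the implicit function theorem, such tools give the reflection principle at finitely nondegenerate points.

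At degenerate points the reflection identities are branched. The analytic proofs then use Weierstrass preparation and Noetherianity. Both can fail in ultradifferentiable local rings, even in quasianalytic ones \cite{ABBNZ,BK}. In this article we prove the reflection principle at all essentially finite points, for smooth and for ultradifferentiable manifolds.

\subsection{The reflection principle}

Let $S\subseteq\C^N$ be a smooth generic submanifold of codimension $d$ and CR dimension $n=N-d\ge1$, with defining function $\rho=(\rho_1,\dots,\rho_d)$ near $p\in S$. Choose coordinates $Z=(z,w)\in\C^n\times\C^d$ centered at $p$ such that $\rho_{\bar w}(0)$ is invertible. In the Taylor series of $\rho$ replace $\bar Z$ by independent variables $(\chi,\upsilon)$, and let $\upsilon=\Theta(Z,\chi)$ be the formal solution of $\rho(Z,\chi,\upsilon)=0$. Then $S$ is \emph{essentially finite} at $p$ if the ideal $I\subseteq\C[[Z]]$ generated by the components of
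\begin{equation}\label{eq:ideal}
 \p_\chi^\al\Theta(Z,0)-\p_\chi^\al\Theta(0,0),\qquad\al\in\N^n,
\end{equation}
has finite codimension $e$. The case $e=1$ is \emph{finite nondegeneracy}. We refer to \cite{BER} for these and the other standard notions of CR geometry.

The following theorem combines \cite{BJT} with Tumanov's extension theorem \cite{Tumanov}.

\begin{theorem}\label{thm:BJT}
Let $S,S'\subseteq\C^N$ be real analytic generic submanifolds, and let $S$ be minimal and essentially finite at $p$. Then every $C^\infty$ CR diffeomorphism $S\to S'$ is real analytic near $p$.
\end{theorem}

For hypersurfaces it was extended to finite mappings in \cite{BR88,DF88}. For $e=1$, Lamel \cite{Lamel} proved the analogue for smooth manifolds and finitely differentiable mappings, and F\"urd\"os \cite{Fuerdoes} the analogue in regular Denjoy--Carleman classes; both also treat mappings into higher dimensions. For $e>1$ there are two kinds of results in the smooth category. Smoothness on a dense open set holds in great generality \cite{BX,LM}. Smoothness at every point holds for pseudoconvex hypersurfaces of finite type, by the $\ol\p$-Neumann method \cite{BC88}. To our knowledge, no general result at degenerate points was available for smooth manifolds without pseudoconvexity, or in ultradifferentiable classes even with pseudoconvexity.

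We call $\cC$ an \emph{admissible class} if $\cC=C^\infty$, or if $\cC=\cE^{[\fM]}$ is the Roumieu or Beurling class of a strongly log-convex weight matrix of moderate growth; see Definition~\ref{def:adm}. This includes the Gevrey classes $\cG^s$, $s>1$, the quasianalytic Denjoy classes, and the classes $\cE^{[\omega]}$ of all concave weight functions $\omega(t)=o(t)$.

Let $H:S\to S'$ be a $C^1$ CR mapping into a generic submanifold $S'=\{\rho'=0\}\subseteq\C^N$ of codimension $d$. We write $\p H$ for the complex linear extension of $dH$, and $\p\rho$ for the matrix $(\p\rho_i/\p Z_j)$. The mapping is \emph{CR transversal} at $p$ if $\p\rho'(H(p))\,\p H(p)$ has rank $d$. CR diffeomorphisms are CR transversal. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\cC$ be an admissible class. Let $S,S'\subseteq\C^N$ be generic submanifolds of class $\cC$ of the same codimension, and let $S$ be essentially finite at $p$. There is an integer $k$, depending only on $(S,p)$, with the following property. Every $C^k$ CR mapping $H:S\to S'$ which is CR transversal at $p$ and extends holomorphically to a wedge with edge $S$ at $p$ is of class $\cC$ near $p$.
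\end{theorem}

The extension to a wedge is automatic if $S$ is minimal at $p$ \cite{Tumanov}. An essentially finite hypersurface is minimal \cite{BER}, and finite D'Angelo type implies essential finiteness \cite{DAngelo}. So we obtain:

\begin{corollary}\label{cor:hyp}
Let $S,S'\subseteq\C^N$, $N\ge2$, be real hypersurfaces of an admissible class $\cC$, and let $S$ be of finite D'Angelo type at $p$. There is $k$ such that every $C^k$ CR diffeomorphism $S\to S'$ is of class $\cC$ near $p$.
\end{corollary}

\subsection{Applications to holomorphic mappings}

By Fefferman's theorem \cite{Fefferman} and its extensions \cite{BC82,Catlin,DF82}, proper holomorphic mappings between bounded pseudoconvex domains of finite type are smooth up to the boundary. The proofs for finite type rest on the regularity of the Bergman projection. One cannot expect this route to preserve a given class, since at weakly pseudoconvex points the closely related Szeg\H{o} projection need not preserve analyticity \cite{Christ}. The mappings nevertheless lose no regularity.

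\begin{theorem}\label{thm:domains}
Let $\cE^{[\fM]}$ be an admissible class. Let $\Omega,\Omega'\subseteq\C^N$, $N\ge2$, be bounded pseudoconvex domains with boundaries of class $\cE^{[\fM]}$, and let $\Omega$ be of finite D'Angelo type. Then every proper holomorphic mapping $H:\Omega\to\Omega'$ is of class $\cE^{[\fM]}$ up to the boundary. In particular, if the boundaries are of Gevrey class $\cG^s$, then
\[
 \sup_\Omega|\p^\al H|\le C^{|\al|+1}\,|\al|!^s\qquad\text{for all }\al\in\N^N.
\]
\end{theorem}

For real analytic hypersurfaces, essential finiteness in Theorem~\ref{thm:BJT} can be weakened to holomorphic nondegeneracy \cite{BHR,Merker}. This stronger theorem does not carry over.

\begin{theorem}\label{thm:counter}
For every $s>2$ there are a hypersurface $S\subseteq\C^3$ of class $\cG^s$, a real algebraic hypersurface $S'\subseteq\C^3$ which is minimal and holomorphically nondegenerate at $0$, and a $C^\infty$ CR diffeomorphism $(S,0)\to(S',0)$ which is not of class $\cG^s$ in any neighborhood of $0$.
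\end{theorem}

\subsection{Outline of the proof}

At distance $\tau$ from the edge, the extension of $H$ satisfies the Cauchy estimates of radius comparable to $\tau$. We improve this radius by a large factor, up to a small error.

The usual reflection argument does so over those points of $S$ where the least singular value $\kappa$ of the linearized reflection identities is much larger than $\tau$ (Section~\ref{sec:reflection}). The new ingredient is that \emph{every} point is linked to such points by a two-constants inequality with exponent $1/2$. The inequality holds on a piece of an approximate Segre variety whose distance from $S$ is $o(\tau)$ (Section~\ref{sec:geometry}). It follows from Lelong's monotonicity formula and an estimate of Chern--Levine--Nirenberg type, and it takes the place of the algebraic arguments in \cite{BJT}.

Finally we sum over the scales $\tau$ (Section~\ref{sec:proofs}). Holomorphic approximants at each scale serve here instead of a single almost analytic extension. This device, in combination with the three circles theorem, goes back to Thilliez's ultradifferentiable version of Joris's theorem \cite{Thilliez20}; see also \cite{NRS}.

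We do not claim that our value of $k$ is optimal, and we do not know whether moderate growth is necessary.

\section{Weights and ultradifferentiable classes}

\subsection{Weight matrices}

For a positive sequence $\seq M=(M_j)$ with $M_0=1$ we put
\[
 m_j:=M_j/j!,\qquad h_{\seq m}(t):=\inf_{j\in\N}m_jt^j .
\]
For $A>0$ and an open set $U$, the space $\cB^{\seq M}_A(U)$ consists of the smooth functions with $\sup_U|\p^\al f|\le CA^{|\al|}M_{|\al|}$ for some $C$ and all $\al$.

Let $\fM$ be a weight matrix, that is, a totally ordered family of such sequences. A function belongs to $\cE^{\{\fM\}}$ if on each relatively compact open subset it lies in $\cB^{\seq M}_A$ for some $\seq M\in\fM$ and some $A$. It belongs to $\cE^{(\fM)}$ if this holds for all $\seq M\in\fM$ and all $A>0$. As in \cite{FNRS}, $[\fM]$ stands for either case.

\begin{definition}\label{def:adm}
Assume that $\seq m$ is log-convex and $m_j^{1/j}\to\infty$ for each $\seq M\in\fM$. Consider the relation
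\begin{equation}\label{eq:mg}
 \exists C\ge1\ \forall i,j\in\N:\quad m_{i+j}\le C^{i+j}m'_im'_j .
\end{equation}
The class $\cE^{\{\fM\}}$ is \emph{admissible} if for each $\seq M\in\fM$ there is $\seq M'\in\fM$ satisfying \eqref{eq:mg}. The class $\cE^{(\fM)}$ is \emph{admissible} if for each $\seq M'\in\fM$ there is $\seq M\in\fM$ satisfying \eqref{eq:mg}.
\end{definition}

Admissible classes contain the real analytic functions. They are stable under derivation and composition, and the implicit function theorem holds in them \cite{RS}.

\begin{example}
The sequences $M_j=j!^s$, $s>1$, and $M_j=j!\,(\log(j+\mathrm e))^{\si j}$, $\si>0$, define admissible classes of both types. The latter are quasianalytic for $\si\le1$. If $\omega$ is a concave weight function with $\omega(t)=o(t)$, then $\cE^{\{\omega\}}$ and $\cE^{(\omega)}$ are admissible, by \cite[Lemma 4.2, Theorem 4.3, Proposition 4.5]{FNRS}.
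\end{example}

\subsection{Holomorphic approximation}

We write $T^J_xf$ for the Taylor polynomial of degree $J$ of $f$ at $x\in\R^D$, regarded as a polynomial on $\C^D$.

\begin{definition}\label{def:rate}
A \emph{rate} is an increasing function $h:(0,1)\to(0,1)$ with $h(r)\le r^2$. A function $f$, smooth near a compact set $Q\subseteq\R^D$, \emph{has rate $h$ on $Q$} if for all sufficiently small $r$ there is $J\ge2$ such that, for all $x\in Q$,
\begin{align*}
 |T_x^Jf(y)-T_x^2f(y)|&\le r^2&&\text{for }y\in\C^D,\ |y-x|<r,\\
 |T_x^Jf(y)-f(y)|&\le h(r)&&\text{for }y\in\R^D,\ |y-x|<r.
\end{align*}
We call $T_x^Jf$ the \emph{approximant} of $f$ at $x$ of radius $r$.
\end{definition}

\begin{lemma}\label{lem:rate}
Let $f$ be smooth near $Q$.
\begin{enumerate}
\item $f$ has rate $r^b$ on $Q$ for every integer $b\ge2$.
\item Let $\seq m$ be log-convex with $m_j^{1/j}\to\infty$. If $f\in\cB^{\seq M}_A$ near $Q$, then $f$ has rate $\min\{r^2,C_fh_{\seq m}(2DAr)\}$ on $Q$ for some $C_f>0$.
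\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take $J=b$. For (2) put $t=2DAr$. On the complex ball of radius $r$, the Taylor term of degree $j$ is at most $C_f2^{-j}m_jt^j$. The same bound holds on the real ball for the remainder $f-T_x^{j-1}f$. By log-convexity, $j\mapsto m_jt^j$ first decreases and then increases. For small $t$ its minimum $h_{\seq m}(t)$ is attained at some $j=J+1\ge3$. Then $|T^J_xf-T^2_xf|\le C_fm_3t^3$ and $|f-T_x^Jf|\le C_fh_{\seq m}(t)\le C_fm_3t^3$. Finally, $C_fm_3t^3\le r^2$ for small $r$.
\end{proof}

\section{Nondegenerate points near an essentially finite point}\label{sec:geometry}

In Sections~\ref{sec:geometry}--\ref{sec:proofs} the manifold $S$ is essentially finite at $p$. After a complex affine change of coordinates, $p=0$ and
\[
 \rho(z,w)=\imag w-\phi(z,\real w),\qquad\phi(0)=0,\quad d\phi(0)=0 .
\]
If $S$ is of class $\cC$, then so is $\phi$. The commuting vector fields
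\begin{equation}\label{eq:L}
 L_j=\frac{\p}{\p\bar z_j}-\sum_{i=1}^d\big(\rho_{\bar w}^{-1}\rho_{\bar z_j}\big)_i\frac{\p}{\p\bar w_i},\qquad j=1,\dots,n,
\end{equation}
annihilate $\rho$ and span the CR bundle along $S$. Their coefficients depend only on $x=(z,\real w)$.

Fix $\ell_0\ge e$ such that $I$ is generated by the series \eqref{eq:ideal} with $|\al|\le\ell_0$, and put
\[
 \ell:=\ell_0+e,\qquad k:=\ell+2 .
\]
This is the integer $k$ of Theorem~\ref{thm:main}. We measure nondegeneracy by the Lipschitz function
\[
 \kappa(Z):=\min_{\xi\in\C^N,\,|\xi|=1}\ \max_{|\al|\le\ell}\big|L^\al(\p\rho\,\xi)(Z)\big| .
\]
Open balls in $\C^N$ are denoted by $B(Z,r)$.

\subsection{A two-constants inequality}

The goal of this section is the following result.

\begin{proposition}\label{prop:hull}
There is a neighborhood $S_0$ of $p$ in $S$ with the following property. For every $K\ge1$ there is $\tau_K>0$ such that for all $0<\tau<\tau_K$ and $q\in S_0$ there are sets $E\subseteq Y\subseteq B(q,1/K)$ with $q\in Y$ such that:
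\begin{enumerate}
\item For each $Z\in Y$ there is $Z^*\in S$ with $|Z-Z^*|\le\tau/K$. If $Z\in E$, then $\kappa(Z^*)\ge K\tau$.
\item Every function $f$ which is holomorphic near $Y$ and bounded on $Y$ satisfies
\[
 |f(q)|^2\le\sup_E|f|\cdot\sup_Y|f| .
\]
\end{enumerate}
\end{proposition}

\subsection{Finite holomorphic mappings}

Let $D\subseteq\C^n$ be a bounded open neighborhood of $0$. Let $g$ be a holomorphic mapping from a neighborhood of $\ol D$ to some $\C^{n'}$, with $g(0)=0$ and $|g|\ge t_0>0$ on $\p D$. We put
\[
 u:=|g|^2,\qquad\be:=i\p\bar\p u,\qquad D_t:=\{z\in D:|g(z)|<t\}.
\]
The fibers of $g$ in $D_{t_0}$ are compact, hence finite. So $g$ is an immersion on a dense open subset of $D_{t_0}$. The form $i\p u\wedge\bar\p u$ has rank at most one and is bounded by $u\be$, whence
\begin{equation}\label{eq:trace}
 0\le n\,i\p u\wedge\bar\p u\wedge\be^{n-1}\le u\,\be^n .
\end{equation}
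The next lemma is a classical form of Lelong's monotonicity formula \cite{Lelong}. We include the short proof.

\begin{lemma}\label{lem:lelong}
Let $t_1\le t_0$, and let $v\ge0$ be continuous and plurisubharmonic on $D_{t_1}$. Then $t^{-2n}\int_{D_t}v\,\be^n$ is increasing in $t\in(0,t_1]$ and is at least $(2\pi)^nv(0)$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be smooth and decreasing on $[0,\infty)$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $t<t_1$ put $\psi(u)=\int_u^\infty\vartheta(s/t^2)\,ds$. Then $\psi\ge0$, $\psi''\ge0$, and \eqref{eq:trace} gives
\[
 0\le\int v\,i\p\bar\p\psi(u)\wedge\be^{n-1}
 \le-\int v\Big(\vartheta(u/t^2)+\frac{u}{nt^2}\vartheta'(u/t^2)\Big)\be^n .
\]
For $F(t)=\int v\,\vartheta(u/t^2)\be^n$ this reads $tF'\ge2nF$. Letting $\vartheta$ increase to the indicator function of $[0,1)$ proves the monotonicity.

Let $z_0$ be a point near $0$ where $g$ is an immersion. Apply the monotonicity to $g-g(z_0)$ and let the radius tend to $0$. The sheet through $z_0$ alone gives
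\[
 \int_{D_t}v\,\be^n\ge(2\pi)^n(t-|g(z_0)|)^{2n}v(z_0).
\]
Now let $z_0\to0$.
\end{proof}

\begin{lemma}\label{lem:twoconst}
Assume that $D\subseteq\{|z|<\varrho\}$, $t_0=2\tau$, and $\int_{D_{2\tau}}\be^n\le A\tau^{2n}$. There is $c=c(n,A)>0$ such that the set
\[
 E_0:=\{z\in D_\tau:|dg(z)\xi|\ge c\,\tau\varrho^{-1}|\xi|\text{ for all }\xi\in\C^n\}
\]
satisfies $|f(0)|^2\le\sup_{E_0}|f|\cdot\sup_{D_\tau}|f|$ for all bounded holomorphic $f$ on $D_\tau$.
\end{lemma}

\begin{proof}
Let $s(z)$ be the least singular value of $dg(z)$. Where $g$ is an immersion, diagonalizing $\be$ gives $s^{-2}\be^n\le n\,i\p\bar\p|z|^2\wedge\be^{n-1}$. Elsewhere $\be^n=0$. Let $\psi\ge0$ be a smooth function on $[0,\infty)$ which is $1$ on $[0,1]$ and $0$ on $[3,\infty)$. We integrate by parts as in \cite{CLN} and use \eqref{eq:trace}:
\begin{align*}
 \int_{D_\tau}s^{-2}\be^n
 &\le n\int\psi(u/\tau^2)\,i\p\bar\p|z|^2\wedge\be^{n-1}\\
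 &=n\int|z|^2\,i\p\bar\p\psi(u/\tau^2)\wedge\be^{n-1}\le C_nA\varrho^2\tau^{2n-2}.
\end{align*}
By Chebyshev's inequality, $\int_{D_\tau\setminus E_0}\be^n\le C_nAc^2\tau^{2n}$. Choose $c$ such that this is at most $\frac12(2\pi)^n\tau^{2n}$.

For $\la>\sup_{E_0}|f|$ the function $v=\log^+(|f|/\la)$ vanishes on $E_0$. Lemma~\ref{lem:lelong} therefore gives $v(0)\le\frac12\sup_{D_\tau}v$. Let $\la$ decrease to $\sup_{E_0}|f|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hull}}

All constants below are independent of $q$ and $\tau$.

\smallskip
\emph{Step 1: Approximate Segre varieties.}
Put $\mu=\ell+e+1$. For $q\in S$ near $p$, take the Taylor polynomial of degree $\mu$ of $\rho(q+\cdot)$ and replace $\bar Z$ by $\zeta=(\chi,\upsilon)$. It has no constant term, and its coefficient vector $a(q)$ depends continuously on $q$. For any complex vector $a$ near $a(p)$, let $\rho_a(Z,\zeta)$ be the polynomial with these coefficients.

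The implicit function theorem gives functions $\Theta_a(Z,\chi)$ and $\iota_a(z)=(z,w_a(z))$, holomorphic in all variables including $a$ and vanishing at the origin, with
\[
 \rho_a(Z,\chi,\Theta_a(Z,\chi))=0,\qquad\rho_a(\iota_a(z),0)=0 .
\]
Thus $\iota_a$ parametrizes the manifold $\{\Theta_a(Z,0)=0\}$. We define
\[
 g_a(z):=\big(\p_\chi^\al\Theta_a(\iota_a(z),0)-\p_\chi^\al\Theta_a(0,0)\big)_{1\le|\al|\le\ell_0}.
\]

Let $\mathfrak m$ be the maximal ideal of $\C[[Z]]$, so that $\mathfrak m^e\subseteq I$. For $|\al|\le\ell_0$, replacing $\Theta$ by $\Theta_{a(p)}$ changes the series \eqref{eq:ideal} only modulo $\mathfrak m^{e+1}\subseteq\mathfrak mI$. By Nakayama's lemma the new series still generate $I$. Hence $\C\{z\}/(g_{a(p)})$ has dimension $e$.

Choose a small polydisc $D^0$ centered at $0$ such that $g_{a(p)}\ne0$ on $\ol{D^0}\setminus\{0\}$. For $a$ near $a(p)$, $|g_a|$ has a uniform positive lower bound on $\p D^0$. Lemma~\ref{lem:lelong} with $v=1$ gives a constant $A$ such that, for small $\tau$,
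\begin{equation}\label{eq:mass}
 \int_{D^0\cap\{|g_a|<2\tau\}}(i\p\bar\p|g_a|^2)^n\le A\tau^{2n}.
\end{equation}

\smallskip
\emph{Step 2: The sets $Y$ and $E$.}
By the holomorphic preparation theorem, $\C\{a-a(p),z\}/(g_a(z))$ is generated by $e$ elements as a module over $\C\{a-a(p)\}$. By the Cayley--Hamilton theorem, the ideal $(g_a(z))$ thus contains for each $j$ a monic polynomial $P_{j,a}(z_j)$ of degree $e$, with coefficients holomorphic in $a$. If $D^0$ was chosen small enough, then for $a$ near $a(p)$
\[
 |P_{j,a}(z_j)|\le C|g_a(z)|,\qquad z\in D^0 .
\]

Divide the disc $|z_j|<\varrho/\sqrt n$ into $e+1$ concentric open annuli of equal width. One of them contains no root of $P_{j,a}$, and on its middle circle $|P_{j,a}|\ge c\varrho^e$. Consequently, if
\[
 \varrho:=C_1\tau^{1/e}
\]
with a large constant $C_1\ge1$, and if $\tau$ is small, there is a polydisc $D\subseteq D^0\cap\{|z|<\varrho\}$ centered at $0$ with $|g_a|\ge2\tau$ on $\p D$. By \eqref{eq:mass}, Lemma~\ref{lem:twoconst} applies to $g_a$ on $D$.

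From now on $a=a(q)$, and we drop the index $a$ from $\Theta$, $\iota$, and $g$. We set
\[
 Y:=q+\iota(D_\tau),\qquad E:=q+\iota(E_0).
\]
Then (2) holds, and $Y\subseteq B(q,C\varrho)$. Note that $\varrho^{e+1}\le C\tau\varrho$.

\smallskip
\emph{Step 3: The distance from $S$.}
Let $z\in D_\tau$ and $Z=(z,w)=\iota(z)$. Since $\rho$ is real, $\rho_a(Z,0)=0$ implies $\rho_a(0,\bar Z)=0$, that is, $\bar w=\Theta(0,\bar z)$. We expand $\Theta(Z,\chi)-\Theta(0,\chi)$ in $\chi$ up to order $\ell_0\ge e$. The constant term vanishes, and the other coefficients are bounded by $|g(z)|<\tau$. Hence
\begin{equation}\label{eq:dist}
 |\Theta(Z,\bar z)-\bar w|\le C\tau\varrho+C\varrho^{\ell_0+1}\le C\tau\varrho .
\end{equation}
It follows that $|\rho(q+Z)|\le|\rho_a(Z,\bar Z)|+C\varrho^{\mu+1}\le C\tau\varrho$. So $q+Z$ lies within $C\tau\varrho$ of $S$.

\smallskip
\emph{Step 4: Nondegeneracy on $E$.}
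Let $z\in E_0$, $Z=\iota(z)$, and $|\xi|=1$. Put
\[
 \delta:=\max_{|\al|\le\ell_0}|\p_\chi^\al\p_Z\Theta(Z,0)\xi|,
\]
and write $\xi=d\iota(z)\xi'+(0,\xi'')$. The term $\al=0$ is $\p_w\Theta(Z,0)\xi''$, and $\p_w\Theta$ is invertible. So $|\xi''|\le C\delta$. The remaining terms then give $|dg(z)\xi'|\le C\delta$. By the definition of $E_0$ and since $\tau\le\varrho$, we get $\delta\ge c\tau/\varrho$.

Taylor's formula of order $e$ at $\chi=\bar z$ shows that
\[
 \delta\le C\max_{|\al|\le\ell}|\p_\chi^\al\p_Z\Theta(Z,\bar z)\xi|+C\varrho^{e+1}.
\]
Let $\cL_j$ be the vector fields obtained from \eqref{eq:L} with $(\rho_a,\zeta)$ in place of $(\rho,\bar Z)$. Along $\upsilon=\Theta(Z,\chi)$ they act as $\p/\p\chi_j$, and there $\p_Z\Theta=-(\p_\upsilon\rho_a)^{-1}\p_Z\rho_a$. By the Leibniz rule and \eqref{eq:dist},
\[
 \delta\le C\max_{|\al|\le\ell}|\cL^\al(\p_Z\rho_a\,\xi)(Z,\bar Z)|+C\tau\varrho .
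\]
The derivatives of order at most $\ell+1$ of $\rho_a(Z,\bar Z)$ and of $\rho(q+Z)$ differ by $O(\varrho^{\mu-\ell})=O(\tau\varrho)$. Therefore
\[
 \kappa(q+Z)\ge c\tau/\varrho-C\tau\varrho .
\]
Since $\kappa$ is Lipschitz and $\varrho\to0$ as $\tau\to0$, Steps 3 and 4 prove (1). \qed

\section{Reflection at nondegenerate points}\label{sec:reflection}

Let $H:S\to S'$ be as in Theorem~\ref{thm:main}. It extends holomorphically to a wedge $\cW=\{Z\text{ near }0:\rho(Z)\in\Gamma\}$, where $\Gamma\subseteq\R^d$ is an open convex cone. After shrinking the wedge, the derivatives $\p^\be H$ with $|\be|\le k$ are bounded on $\cW$ and continuous up to $S$, and their boundary values are CR functions of class $C^{k-|\be|}$; see \cite[Chapter VII]{BER}.

Fix a unit vector $v\in\Gamma$, and put $\nu_0:=(0,v)\in\R^N$ and $\nu:=i\nu_0$. There is $0<\ga<1$ such that
\begin{equation}\label{eq:cone}
 B(q+t\nu,\ga t)\subseteq\cW\qquad\text{for }q\in S\text{ near }p,\ 0<t<\ga .
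\end{equation}

\subsection{The reflection identities}

We parametrize $S$ by $x=(z,\real w)$ and put $\seq H:=(\p^\be H)_{|\be|\le\ell}$. Since $L_jH=0$, the chain rule gives, for every smooth function $f$ and $|\al|\le\ell$,
\[
 L^\al(f\circ H)=\sum_{|\al'|\le|\al|}(\p_{\bar Z'}^{\al'}f)(H)\,\Pi_{\al\al'}(x,\Lambda),
 \qquad\Lambda=(\ol{\p^\be H})_{1\le|\be|\le\ell}.
\]
Here the $\Pi_{\al\al'}$ are polynomials in $\Lambda$, independent of $f$, whose coefficients are functions of $x$ of class $\cC$. We define
\[
 \cR(x,Z',\Lambda):=\Big(\sum_{\al'}\p_{\bar Z'}^{\al'}\rho'(Z')\,\Pi_{\al\al'}(x,\Lambda)\Big)_{|\al|\le\ell}.
\]
This function is of class $\cC$ and holomorphic in $\Lambda$. From $\rho'\circ H=0$ we obtain
\begin{equation}\label{eq:refl}
 \cR\big(x,H,(\ol{\p^\be H})_{1\le|\be|\le\ell}\big)=0\qquad\text{on }S .
\end{equation}
For $q\in S$ let $\cA(q)$ be the matrix $\p\cR/\p Z'$ at the corresponding argument in \eqref{eq:refl}. Then $\cA(q)\xi'=\big(L^\al[(\p\rho'\circ H)\xi'](q)\big)_{|\al|\le\ell}$.

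\begin{lemma}\label{lem:left}
If $q\in S$ is near $p$ and $\kappa(q)>0$, then $\cA(q)$ has a left inverse of norm at most $C/\kappa(q)$.
\end{lemma}

\begin{proof}
The matrix $\p H$ maps $\ker\p\rho$ into $\ker\p\rho'$. Hence $(\p\rho'\circ H)\,\p H=b\,\p\rho$ on $S$, with a $d\times d$ matrix $b$ of class $C^{k-1}$. By transversality $b(p)$ is invertible. As $\p H$ is CR,
\[
 \cA(q)\,\p H(q)\,\xi=\big(L^\al(b\,\p\rho\,\xi)(q)\big)_{|\al|\le\ell}.
\]
By the Leibniz rule, the right-hand side arises from $(L^\al(\p\rho\,\xi)(q))_\al$ by a block triangular matrix with diagonal blocks $b(q)$. So its norm is at least $c\kappa(q)|\xi|$. In particular the square matrix $\p H(q)$ is invertible. Since it is bounded, $|\cA(q)\xi'|\ge c'\kappa(q)|\xi'|$ for all $\xi'\in\C^N$.
\end{proof}

\subsection{An approximate edge-of-the-wedge theorem}

Let $\Gamma_1\subseteq\R^N$ be the image of $(0,\infty)^N$ under a linear isomorphism. We write
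\[
 W_\pm(r):=\{\si\in\C^N:|\si|<r,\ \pm\imag\si\in\Gamma_1\},\qquad W_0(r):=\{\si\in\R^N:|\si|<r\}.
\]
The following lemma is obtained from the integral formula in Rudin's proof of the edge-of-the-wedge theorem \cite{Rudin}.

\begin{lemma}\label{lem:edge}
There are $c,C>0$, depending only on $\Gamma_1$, with the following property. Let $F_\pm$ be holomorphic on $W_\pm(1)$, continuous up to $W_0(1)$, and bounded by $1$. Assume that $F_+$ is $1$-Lipschitz and that $|F_+-F_-|\le\eta$ on $W_0(1)$. Then there is a holomorphic function $G$ on $\{|\si|<c\}$ with $|G|\le1$ and $|G-F_+|\le C\eta^{1/4}$ on $W_+(c)$.
\end{lemma}

\begin{proof}
We may assume $0<\eta<1/4$. After a linear change of variables, $\Gamma_1=(0,\infty)^N$ and the unit ball is replaced by a convex set containing the polydisc $\|\si\|_\infty\le3$. For $\|\si\|_\infty<1/2$ and $|\la|\le1$ put
\[
 \varphi_j(\si,\la):=\frac{\si_j+\la}{1+\si_j\la},\qquad
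 \imag\varphi_j=\frac{(1-|\si_j|^2)\imag\la+(1-|\la|^2)\imag\si_j}{|1+\si_j\la|^2}.
\]
Then $|\varphi_j|\le3$. If $|\la|=1$ or $\si$ is real, all $\imag\varphi_j$ have the sign of $\imag\la$. In these cases let $f_\si(\la):=F_\pm(\varphi(\si,\la))$ for $\pm\imag\la>0$. The function
\[
 G(\si):=\frac1{2\pi}\int_0^{2\pi}f_\si(e^{it})\,dt
\]
is holomorphic and bounded by $1$.

Let $\si$ be real. Then $f_\si$ is holomorphic on both half discs, with a jump of size at most $\eta$ across $(-1,1)$. Adding the Cauchy formulas for the two half discs gives
\[
 f_\si(i\delta)=G(\si)+O(\delta)+O(\eta/\delta),\qquad0<\delta<1/2 .
\]
Moreover $f_\si(i\delta)=F_+(\si)+O(\delta)$. Taking $\delta=\sqrt\eta$ we find $|G-F_+|\le C\sqrt\eta$ at real points.

Finally let $\si=s+iy$ be small with $y\in\Gamma_1$. Apply the two-constants theorem to $\la\mapsto(G-F_+)(s+\la y/\|y\|_\infty)$ on the upper half disc of radius $1/4$. At $\la=i\|y\|_\infty$ the diameter has harmonic measure at least $1/2$.
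\end{proof}

\subsection{Approximate holomorphic extension}

Fix compact neighborhoods of $x=0$ and of the argument of $\cR$ in \eqref{eq:refl} at $p$. We say that \emph{the data have rate $h$} if $\phi$ and $\cR$ have rate $h$ on these sets.

\begin{proposition}\label{prop:reflect}
There are $C_0\ge1$ and a neighborhood $S_1$ of $p$ in $S$ with the following property. Suppose that the data have rate $h$, that $K\ge4C_0$, and that $\tau>0$ is sufficiently small, depending on $h$ and $K$. If $q\in S_1$ and $\kappa(q)\ge K\tau$, then there is a holomorphic mapping $G$ on $B(q,K\tau/C_0)$ with $|G|\le C_0$ and
\[
 |G-H|\le C_0\,h(K\tau)^{1/8}\qquad\text{on }B(q+\tau\nu,\tau/C_0).
\]
\end{proposition}

\begin{proof}
Choose $\Gamma_1\ni\nu_0$ so narrow that $\big|y/|y|-\nu_0\big|<\ga/4$ for $y\in\Gamma_1$. Choose $0<\ga_1<\ga/16$ such that $\Gamma_1$ contains the real ball of radius $4\ga_1$ about $\nu_0$. We take $S_1$ so small that $|d\phi|\le\ga_1/2$ there.

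Let $C_1\ge2$ be a constant which is large compared with the bounds for $\p^\be H$, $|\be|\le k$. With a small constant $0<\ep\le1/C_1$, to be fixed in Step 2, put
\[
 R:=K\tau,\qquad r:=\ep R,\qquad\eta:=h(C_1r)\le\min\{h(R),C_1^2r^2\}.
\]
All approximants will have radius $C_1r$. In Steps 1 and 2, the constants in $O(\cdot)$ do not depend on $h$, $K$, $\tau$, $q$, or $\ep$.

\smallskip
\emph{Step 1: Straightening the edge.}
Let $x_0\in\C^n\times\R^d$ be the parameter of $q$, and regard $\R^N=\R^n\times\R^d$ as a subspace of $\C^n\times\R^d$. For small $\si\in\R^N$ the point
\[
 \Psi(\si):=q+\si+i\big(0,\phi(x_0+\si)-\phi(x_0)\big)
\]
lies on $S$ and has parameter $x_0+\si$. Let $\Psi^*$ be the polynomial obtained by replacing $\phi(x_0+\si)$ by its approximant, and put $\Phi:=\Psi^*+2\ga^{-1}\eta\,\nu$. By the Cauchy estimates, for complex $|\si|<r$,
\[
 \Phi(0)=q+O(r^2),\qquad d\Phi(\si)=d\Psi(0)+O(r),\qquad d^2\Phi(\si)=O(1).
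\]
In particular $\|d\Phi-\mathrm{Id}\|\le\ga_1$ if $r$ is small.

Let $\si=s+iy\in W_+(r)\cup W_0(r)$ and $t=|y|+2\eta/\ga$. Then
\[
 |\Phi(\si)-\Psi(s)-t\nu|\le\eta+(\ga/4+\ga_1)|y|\le\ga t/2 .
\]
By \eqref{eq:cone}, $\Phi(\si)\in\cW$, and the segment from $\Psi(s)$ to $\Phi(\si)$ lies in $\cW\cup S$. The first and second derivatives of $\seq H$ are bounded, because $k=\ell+2$. Since $W_+(r)\cup W_0(r)$ is convex, we obtain
\begin{align}
 \seq H(\Phi(\si))&=\seq H(q)+\p\seq H(q)\,d\Psi(0)\si+O(r^2),&&\si\in W_+(r)\cup W_0(r),\label{eq:taylorH}\\
 \seq H(\Phi(\si))&=\seq H(\Psi(\si))+O(\eta),&&\si\in W_0(r).\label{eq:edgeH}
\end{align}
We set $F_+:=H\circ\Phi$.

\smallskip
\emph{Step 2: The reflected mapping.}
Take the approximant of $\cR$ at the argument in \eqref{eq:refl} that corresponds to $q$, and restrict it to $x=x_0+\si$. This is a polynomial in $\si$, $Z'$, $\bar Z'$, and $\Lambda$. We regard $\bar Z'$ as an independent variable and write $\cR^*(\si,Z',(\bar Z',\Lambda))$. Define
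\[
 Z_0'(\si):=H(q)+\p H(q)\,d\Psi(0)\si,\qquad
 \Xi(\si,Z'):=\cR^*\big(\si,Z',\ol{\seq H(\Phi(\bar\si))}\big),
\]
for $\si\in W_-(r)\cup W_0(r)$ and $|Z'-Z_0'(\si)|<r$. The function $\Xi$ is continuous, holomorphic in $Z'$, and holomorphic in $\si\in W_-(r)$.

By the choice of $C_1$, the arguments of $\cR^*$ stay within $C_1r/2$ of the center. There $\cR^*$ is uniformly Lipschitz and differs from the Taylor polynomial of degree one of $\cR$ by $O(r^2)$. Differentiating \eqref{eq:refl} along $\Psi$ at $\si=0$ gives a linear identity in $\si$, which remains true for complex $\si$. Together with \eqref{eq:taylorH} it yields
\[
 \Xi(\si,Z')=\cA(q)\big(Z'-Z_0'(\si)\big)+O(r^2).
\]

Let $\cA^{-}$ be the left inverse from Lemma~\ref{lem:left}, so that $\|\cA^{-}\|\le C/R$. Then
\[
 Z'-\cA^{-}\Xi(\si,Z')=Z_0'(\si)+O(\ep r).
\]
Fix $\ep$ so small that the error is at most $r/4$. By the Cauchy estimates, the left-hand side is then a contraction with constant $1/2$ of the closed ball of radius $r/2$ about $Z_0'(\si)$. Its fixed point $F_-(\si)$ is a uniform limit of iterates. Hence $F_-$ is holomorphic on $W_-(r)$ and continuous up to the edge.

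For real $\si$ the point $H(\Psi(\si))=Z'_0(\si)+O(r^2)$ lies in that ball. By \eqref{eq:refl}, \eqref{eq:edgeH}, and Definition~\ref{def:rate}, we have $\Xi(\si,H(\Psi(\si)))=O(\eta)$. So this point is within $O(\eta/R)$ of the fixed point. Using \eqref{eq:edgeH} once more, and $h(R)\le R^2$, we get
\[
 |F_+-F_-|\le C\eta/R\le C\,h(R)^{1/2}\qquad\text{on }W_0(r).
\]

\smallskip
\emph{Step 3: Gluing.}
After rescaling, Lemma~\ref{lem:edge} gives a holomorphic mapping $G_1$ on $\{|\si|<cr\}$ with $|G_1|\le C$ and $|G_1-F_+|\le Ch(R)^{1/8}$ on $W_+(cr)$. Since $\|d\Phi-\mathrm{Id}\|\le\ga_1$, the mapping $G:=G_1\circ\Phi^{-1}$ is defined on $B(q,cr/4)$.

Suppose that $cr/4\ge2\tau$, which holds if $K\ge 8/(c\ep)$. For small $\tau$ we also have $|\Phi(0)-q|\le\ga_1\tau$. If $Z\in B(q+\tau\nu,\ga_1\tau)$ and $\si=\Phi^{-1}(Z)$, then $|\si|\le3\tau/2$ and $|\si-i\tau\nu_0|<4\ga_1\tau$. Thus $\si\in W_+(cr)$ and $|G(Z)-H(Z)|\le Ch(R)^{1/8}$. The proposition follows with any $C_0\ge\max\{C,1/\ga_1,4/(c\ep)\}$.
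\end{proof}

\section{Regularity of CR mappings}\label{sec:proofs}

\subsection{The main estimate}

We keep the setting of Section~\ref{sec:reflection} and write $\|D^jH(Z)\|:=\sup_{|\xi|=1}|\p_\xi^jH(Z)|$, where $\p_\xi=\sum\xi_i\,\p/\p Z_i$. One estimate covers all classes.

\begin{theorem}\label{thm:estimate}
There are constants $C,\theta>0$ and a neighborhood $S_2$ of $p$ in $S$ with the following property. If the data have rate $h$, then there is $\tau_0>0$ such that
\begin{equation}\label{eq:main}
 \frac{\|D^jH(q+\tau\nu)\|}{j!}\le C^{j+1}\Big(\tau_0^{-j}+\sup_{0<r<1}r^{-j}h(r)^\theta\Big)
\end{equation}
for all $j\in\N$, $q\in S_2$, and $0<\tau\le\tau_0$.
\end{theorem}

\begin{proof}
All constants are independent of $h$. Only the threshold for $\tau$ depends on it.

\smallskip
\emph{Step 1: Improved Cauchy estimates.}
Let $K\ge\max\{4C_0,2/\ga\}$ and let $\tau$ be small. Take $E\subseteq Y$ from Proposition~\ref{prop:hull}, and put $\eta:=h(K\tau)^{1/8}$. If $K$ is large and $S_2$ is small, all points $Z^*$ lie in $S_1$ and satisfy \eqref{eq:cone}.

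For $Z\in Y$ we have $B(Z+\tau\nu,\ga\tau/2)\subseteq\cW$. Hence
\[
 \|D^jH(Z+\tau\nu)\|/j!\le C\,(2/\ga\tau)^j .
\]
For $Z\in E$ we apply Proposition~\ref{prop:reflect} at $Z^*$. The Cauchy estimates for $G$ and for $H-G$ give
\[
 \|D^jH(Z+\tau\nu)\|/j!\le C_0\,(2C_0/\tau)^j\,(K^{-j}+\eta).
\]
Now apply Proposition~\ref{prop:hull}(2) to the components of $\p_\xi^jH(\cdot+\tau\nu)$. We obtain
\begin{equation}\label{eq:improved}
 \|D^jH(q+\tau\nu)\|/j!\le C_2^{j+1}\tau^{-j}\,(K^{-j}+\eta)^{1/2},
\end{equation}
where $C_2$ does not depend on $K$. We fix $K$ such that $C_2K^{-1/2}\le1/8$.

\smallskip
\emph{Step 2: Approximants reaching across $S$.}
Let $J\ge0$ be the largest integer with $K^{-J}\ge\eta$. Let $T_\tau$ be the Taylor polynomial of degree $J$ of $H$ at $q+\tau\nu$. By \eqref{eq:improved}, its term of degree $j$ has norm at most $2C_2(8\tau)^{-j}$. Thus
\begin{equation}\label{eq:big}
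 |T_\tau|\le4C_2\qquad\text{on }B(q+\tau\nu,4\tau).
\end{equation}
Since $H$ is bounded on $B(q+\tau\nu,\ga\tau)$ and $2^{-J}\le2\eta^{\log2/\log K}$, there is $\theta_1>0$ such that
\begin{equation}\label{eq:small}
 |H-T_\tau|\le C\,2^{-J}\le C\,h(K\tau)^{\theta_1}\qquad\text{on }B(q+\tau\nu,\ga\tau/2).
\end{equation}

\smallskip
\emph{Step 3: Summation.}
Let $\tau_0<1/K$ be so small that the above applies to all $\tau\le\tau_0$. Put $\ga'=\ga/4$, $\tau_i=(1-\ga')^i\tau_0$, and $q_i=q+\tau_i\nu$. The polynomial $T_{\tau_{i+1}}-T_{\tau_i}$ is bounded by $8C_2$ on $B(q_{i+1},3\tau_i)$, by \eqref{eq:big}. It is bounded by $Ch(K\tau_i)^{\theta_1}$ on $B(q_{i+1},\ga'\tau_i)$, by \eqref{eq:small}. The three circles theorem, applied on the complex lines through $q_{i+1}$, gives $0<\theta\le\theta_1/2$ such that
\[
 |T_{\tau_{i+1}}-T_{\tau_i}|\le C\,h(K\tau_i)^{2\theta}\qquad\text{on }B(q_{i+1},2\tau_i).
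\]

Let $Z=q+\tau\nu$ with $\tau_{l+1}<\tau\le\tau_l$, and write
\[
 H=T_{\tau_0}+\sum_{i<l}(T_{\tau_{i+1}}-T_{\tau_i})+(H-T_{\tau_l}).
\]
The three kinds of terms have been estimated on balls which contain $B(Z,\tau_0)$, $B(Z,\tau_i)$, and $B(Z,\ga'\tau_l)$, respectively. Therefore
\[
 \frac{\|D^jH(Z)\|}{j!}\le C\tau_0^{-j}+C\sum_{i\ge0}(\ga'\tau_i)^{-j}\,h(K\tau_i)^{2\theta}.
\]
Since $\sum_ih(K\tau_i)^\theta\le\sum_i(1-\ga')^{2\theta i}<\infty$, this implies \eqref{eq:main}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The functions $q\mapsto H(q+\tau\nu)$ converge to $H$ on $S_2$ as $\tau\to0$. By stability under composition and the Arzel\`a--Ascoli theorem, it suffices to show that the derivatives of $H$ at $q+\tau\nu$ satisfy the bounds of the class $\cC$, uniformly in $q\in S_2$ and small $\tau$.

Let $\cC=C^\infty$. By Lemma~\ref{lem:rate}(1) the data have rate $r^b$ for every integer $b\ge2$. If $b\ge j/\theta$, the right-hand side of \eqref{eq:main} is finite. So all derivatives are bounded.

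Let $\cC=\cE^{[\fM]}$, and fix a power $b$ of $2$ with $b\ge1/\theta$. By iterating \eqref{eq:mg} we find $\seq M,\seq M'\in\fM$ and $C_3$ with
\[
 m_{bj}^{1/b}\le C_3^j\,m_j',\qquad j\in\N .
\]
In the Roumieu case we start with $\seq M$ and $A$ such that the data lie in $\cB^{\seq M}_A$, and then choose $\seq M'$. In the Beurling case we start with an arbitrary $\seq M'$ and then choose $\seq M$; the data lie in $\cB^{\seq M}_A$ for every $A>0$.

By Lemma~\ref{lem:rate}(2), the data have a rate $h(r)\le C'h_{\seq m}(2DAr)$, where $D$ is the number of real variables of $\cR$. Hence
\[
 r^{-j}h(r)^\theta\le r^{-j}\big(C'm_{bj}(2DAr)^{bj}\big)^{1/b}\le (C')^{1/b}\,(2DC_3A)^jm'_j .
\]
Since $(m_j')^{1/j}\to\infty$, the term $\tau_0^{-j}$ satisfies the same bound with another constant in front. Thus
\begin{equation}\label{eq:final}
 \|D^jH(q+\tau\nu)\|\le C''\,(2CDC_3A)^jM'_j,\qquad j\in\N .
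\end{equation}
Here $C$ is the constant in \eqref{eq:main}, and $CDC_3$ does not depend on $A$. This proves both cases. \qed

\subsection{Proof of Theorem \ref{thm:domains}}

The domain $\Omega$ satisfies condition R \cite{Catlin}. So $H$ is smooth on $\ol\Omega$ \cite{BC82,DF82}.

Let $p\in\p\Omega$. Near $H(p)$ the domain $\Omega'$ has a smooth defining function $\rho'$, negative inside, such that $-(-\rho')^{2/3}$ is plurisubharmonic in $\Omega'$ \cite{DF77}. By the Hopf lemma, $|\rho'\circ H|\ge ct^{3/2}$ at distance $t$ from $p$ on the inner normal. Hence the normal derivative of $\rho'\circ H$ at $p$ is not zero, that is, $H$ is CR transversal.

The boundary $\p\Omega$ is essentially finite at $p$ \cite{DAngelo}. So \eqref{eq:final} holds with $\cW$ equal to $\Omega$ near $p$, and the points $q+\tau\nu$ fill a one-sided neighborhood of $p$. Finitely many such neighborhoods cover $\Omega$ up to a compact subset, and on that subset $H$ satisfies analytic estimates. \qed

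\section{A holomorphically nondegenerate counterexample}

We now prove Theorem~\ref{thm:counter}. The mechanism is the loss of Gevrey regularity in the division by a polynomial whose complex zeros approach the domain to high order; cf.\ Thilliez \cite{Thilliez01}.

\subsection{The construction}

Let $s>2$ and $a:=1/(s-1)<1$. The function
\[
 f(w):=\exp\big(-(-iw)^{-a}\big)
\]
is holomorphic and bounded by $\exp(-c|w|^{-a})$ in a sector about the positive imaginary axis of opening greater than $\pi$. By the Cauchy estimates it is of class $\cG^s$ on $\{\imag w\ge0\}$ and flat at $0$. By \cite{Bruna}, its restriction to this half plane extends to a $\cG^s$ function near $0\in\C$. With $g(z_1,w):=w-iz_1^2+iz_1^4$ we set
\begin{align*}
 S&:=\{\imag w=|z_1|^2+|g(z_1,w)z_2+f(w)|^2\},\\
 S'&:=\{\imag w=|z_1|^2+|g(z_1,w)z_2|^2\}.
\end{align*}
Near $0$ these are hypersurfaces, $S$ of class $\cG^s$ and $S'$ real algebraic. The Levi form of $S'$ is not zero at $0$, so $S'$ is minimal. It is nondegenerate where $g\ne0$, since there $(z_1,gz_2,w)$ maps $S'$ locally biholomorphically to the Heisenberg hypersurface. So $S'$ is holomorphically nondegenerate.

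If $z_1=x+iy$ is small and $\imag w\ge|z_1|^2$, then
\[
 \imag g\ge2y^2+\real z_1^4\ge c|z_1|^4 .
\]
Hence $|w|\le|g|+C|z_1|^2\le C|g|^{1/2}$. It follows that all derivatives of $F:=f/g$ tend to $0$ faster than any power as $(z_1,w)\to0$ in this region. So $F$, extended by $0$ where $z_1=w=0$, is a smooth CR function on $S$ which is flat at $0$. Therefore
\[
 H(z_1,z_2,w):=(z_1,\ z_2+F(z_1,w),\ w)
\]
is a $C^\infty$ CR diffeomorphism $(S,0)\to(S',0)$.

\subsection{Loss of regularity}

Suppose that $H$, and hence $F|_S$, is of class $\cG^s$ near $0$. The complex vector field tangent to $S$ which acts on holomorphic functions as $\p/\p w$ has $\cG^s$ coefficients. Iterating it we get
\[
 |\p_w^jF|\le C^{j+1}j!^s\qquad\text{on }S\text{ near }0 .
\]

For small $x>0$ put $w_x=ix^2$ and $w_x^*=i(x^2-x^4)$. The point $(x,-F(x,w_x),w_x)$ lies on $S$, and $f(w)=(w-w_x^*)F(x,w)$. By the Leibniz rule the following sum telescopes:
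\[
 \sum_{j=0}^l\frac{f^{(j)}(w_x)}{j!}(w_x^*-w_x)^j=-\frac{\p_w^lF(x,w_x)}{l!}\,(w_x^*-w_x)^{l+1}.
\]
Taylor's formula for $f$ on the imaginary axis now gives $|f(w_x^*)|\le C^{l+1}l!^{s-1}x^{4l}$ for all $l$. Minimizing over $l$ yields
\[
 |f(w_x^*)|\le C\exp(-cx^{-4a}).
\]
For small $x$ this contradicts $f(w_x^*)=\exp(-(x^2-x^4)^{-a})$. \qed

\end{document}
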